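\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DIST}{\mathrm{DIST}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bZ}{\boldsymbol{Z}}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator*{\Res}{Res}

\title{The approximate degree of $k$-distinctness, with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\DIST^k_{n,R}$ be the function that decides whether every value in a list $x\in[R]^n$ occurs fewer than $k$ times. For every fixed $k\ge2$, every $R\ge 2n/(k-1)$, and every $e^{-n}\le\eps\le 1/3$, we determine its $\eps$-approximate degree:
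\[
  \deg_\eps(\DIST^k_{n,R})=\Theta\bigl(n^{1-\gamma}\log^{\gamma}(1/\eps)\bigr),
  \qquad \gamma=\frac{2^{k-2}}{2^k-1}.
\]
Our contribution is the lower bound, which matches upper bounds of Belovs and Sherstov. For example, at constant error the answer is $\Theta(n^{5/7})$ for $k=3$ and $\Theta(n^{11/15})$ for $k=4$. The earlier lower bounds on approximate degree were $\Omega(n^{2/3})$ and $\widetilde\Omega(n^{11/16})$.

The proof resembles the interpolation argument behind the one-block decoupling inequality of O'Donnell and Zhao. It also shows that testing $k$-collision-freeness takes $\Omega(n^{1-2\gamma})$ quantum queries, matching the exponent of the known tester.
\end{abstract}

\section{Introduction}

The \emph{approximate degree} of a function is the least degree of a real polynomial that approximates it pointwise. It is a lower bound on quantum query complexity~\cite{BBC+01}. It can be much smaller than quantum query complexity, so a lower bound on approximate degree is the stronger statement. Such a bound also transfers to other models, including quantum communication; see the survey~\cite{BT22}.

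A standard test case is \emph{$k$-distinctness}: given $n$ items, decide whether some $k$ of them are equal. The case $k=2$ was settled by Aaronson and Shi~\cite{AS04}. For each $k\ge 3$, the upper and lower bounds on approximate degree have differed by a power of~$n$. The lower bounds came from intricate dual polynomials~\cite{BKT20,MTZ20}.

In this paper we close the gap without constructing a dual polynomial. Our approach is related to an idea of O'Donnell and Zhao~\cite{OZ15}. They move all the variables of a polynomial along a single one-parameter path of admissible inputs, and then interpolate in the parameter. The loss is polynomial in the degree and does not depend on the number of variables. Their paths are line segments and circular arcs. We observe that a path may bend much more than this, provided that its $r$th moments have degree at most $r$ in the parameter. Most of our work goes into finding a path that creates $k$-collisions as quickly as this rule permits.

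Here is a summary of the results, with $\gamma=2^{k-2}/(2^k-1)$.
\begin{itemize}
\item (Corollary~\ref{cor:dist}.) The $\eps$-approximate degree of $k$-distinctness is $\Theta(n^{1-\gamma}\log^\gamma(1/\eps))$. No logarithmic factors are lost, and a range of linear size suffices.
\item (Theorem~\ref{thm:main}.) Distinguishing lists with no $k$-collision from lists with $k$-collisions at $m$ different values requires degree $\Omega(n/(nm)^\gamma)$.
\item (Corollary~\ref{cor:test}.) Testing $k$-collision-freeness requires $\Omega(n^{1-2\gamma})$ quantum queries. This closes the gap in the exponent left by Apers, Magniez, Sen and Szab\'o~\cite{AMSS24}.
\end{itemize}

\subsection{Definitions}

Throughout, $k\ge2$ is fixed. The letter $C$, and the notations $O(\cdot)$ and $\Omega(\cdot)$, stand for positive constants that depend only on~$k$. We write $\N=\{0,1,2,\dots\}$, and $|z|=\sum_j z_j$ for $z\in\N^N$. We set
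\[
  \beta=2-2^{2-k},\qquad \gamma=\frac1{2+\beta}=\frac{2^{k-2}}{2^k-1}.
\]

\begin{definition}
A function $P:[R]^n\to\R$ has \emph{degree at most $D$} if it is a sum of functions that each depend on at most $D$ coordinates. For a partial $\{0,1\}$-valued function $F$ on $[R]^n$, we let $\deg_\eps(F)$ be the least degree of a function $P:[R]^n\to[-\eps,1+\eps]$ satisfying $|P-F|\le\eps$ on the domain of~$F$.
\end{definition}

This is the usual degree in the indicator variables $[x_i=j]$. A polynomial of degree $D$ in the bits of the items has degree at most $D$ in this sense, so our lower bounds also hold for the binary encoding. A quantum algorithm for $F$ with error $\eps$ makes at least $\deg_\eps(F)/2$ queries~\cite{BBC+01}.

\begin{definition}
A list $x\in[R]^n$ has a \emph{$k$-collision at $j$} if the value $j$ occurs in $x$ at least $k$ times. The partial function $\DIST^{k,m}_{n,R}$ equals $1$ if $x$ has no $k$-collision. It equals $0$ if $x$ has $k$-collisions at $m$ or more values. When $m=1$ the function is total, and we write it as $\DIST^k_{n,R}$.
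\end{definition}

\subsection{A standard inequality}

We need one fact from approximation theory.

\begin{theorem}\label{thm:cheb}
If $h$ is a real univariate polynomial of degree at most $D$ and $0<t_1\le1/4$, then
\[
  |h(0)|\le e^{3D\sqrt{t_1}}\max_{t\in[t_1,1]}|h(t)|.
\]
\end{theorem}

Indeed, the extremal growth property of the Chebyshev polynomial $T_D$~\cite{Riv90} gives this inequality with the factor
\[
  T_D\Bigl(\frac{1+t_1}{1-t_1}\Bigr)\le\Bigl(\frac{1+\sqrt{t_1}}{1-\sqrt{t_1}}\Bigr)^D\le e^{3D\sqrt{t_1}}.
\]

\section{Earlier bounds, and interpolation along a path}

\subsection{Earlier bounds for $k$-distinctness}

Ambainis~\cite{Amb07} solved $k$-distinctness with $O(n^{k/(k+1)})$ quantum queries. Belovs~\cite{Bel12} improved this to $O(n^{1-\gamma})$. Sherstov later constructed approximating polynomials directly, for every error. We use the following case of his theorem on $k$-element distinctness.

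\begin{theorem}[\cite{She20}]\label{thm:upper}
For all $n$ and $R$, and all $e^{-n}\le\eps\le1/3$,
\[
  \deg_\eps(\DIST^k_{n,R})=O\bigl(n^{1-\gamma}\log^\gamma(1/\eps)\bigr).
\]
\end{theorem}

For $k=2$ this is tight. That was shown in~\cite{AS04,Amb05} for constant error, and by Sherstov and Thaler~\cite{ST23} for small error. For larger $k$, Bun, Kothari and Thaler~\cite{BKT20} proved a lower bound of $\widetilde\Omega(n^{3/4-1/(2k)})$. Mande, Thaler and Zhu~\cite{MTZ20} raised it to $\widetilde\Omega(n^{3/4-1/(4k)})$, which is the best bound on approximate degree that we know of. For comparison,
\[
  1-\gamma=\frac34-\frac1{4(2^k-1)}.
\]

\begin{remark}
More is known about quantum algorithms than about polynomials. Liu and Zhandry~\cite{LZ19} determined the cost of \emph{finding} a $k$-collision in a random function, using compressed oracles. A 2026 preprint of Belovs~\cite{Bel26}, which we cite from memory, proves the tight bounded-error quantum lower bound for $k$-distinctness by a related method. To our knowledge neither argument bounds approximate degree. Our theorem implies the bounded-error quantum bound for $k$-distinctness, but we claim no novelty for that consequence.
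\end{remark}

\begin{remark}
Pednekar and Podder~\cite{PP26} recently proved that approximate degree is multiplicative under composition of total functions. In terms of frequencies, $k$-distinctness is the negation of an OR of thresholds. However, the frequencies must sum to at most $n$. This constraint couples the blocks and lowers the degree, so their theorem does not apply.
\end{remark}

\subsection{Our path theorem, and one-block decoupling}

We first recall a related idea. Let $f$ be a multilinear polynomial of degree $D$. Its one-block decoupled version is
\[
  \breve f(y,z)=\sum_i y_i\,\partial_if(z).
\]
O'Donnell and Zhao~\cite[Section~4]{OZ15} recover $\breve f$ by interpolating values of $f$ along a path of mixtures of $y$ and $z$. On the Boolean cube the loss is $O(D^2)$.

The same mechanism applies to a polynomial
\begin{equation}\label{eq:basis}
  p(z)=\sum_{r\in\N^N,\ |r|\le D}c_r\prod_{j=1}^N\binom{z_j}{r_j}
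\end{equation}
in integer variables. Let the coordinates of $\bz$ be independent, with a common law $\pi_t$. Suppose that $\E\binom{\bz_j}{r}$ is a polynomial in $t$ of degree at most $r$, for each $r$. Then $h(t)=\E p(\bz)$ is a polynomial of degree at most $D$. By the product rule, $h'(0)$ is a one-block decoupled sum: in each monomial one factor is differentiated and the others are averaged over $\pi_0$. If $h$ is bounded on $[0,1]$, then Markov's inequality gives $|h'(0)|=O(D^2)$.

We will take $\bz_j$ to be the number of occurrences of the value $j$. We therefore want a path that begins with no $k$-collisions and acquires them quickly. Its tails must also be light, so that the list rarely has more than $n$ items. The following theorem supplies such a path. It is proved in Section~\ref{sec:proofs}.

\begin{theorem}\label{thm:path}
There is a constant $\kappa>0$, depending only on $k$, with the following property. For every real $U\ge1$ there are probability distributions $(\pi_t)_{0\le t\le1}$ on $\N$ such that, for $\bZ_t\sim\pi_t$:
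\begin{enumerate}
\item[(a)] for each $r\in\N$, the moment $\E\binom{\bZ_t}{r}$ is a polynomial in $t$ of degree at most $r$;
\item[(b)] $\E\exp\bigl(\bZ_t/(20U)\bigr)\le1+1/(160U)$ for all $t$;
\item[(c)] $\Pr[\bZ_0\ge k]=0$, and $\Pr[\bZ_t\ge k]\ge\kappa\min(1,U^\beta t)$ for all $t$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $k=2$ there is a simple model of this behavior. Put $u=Ut$, and give each $z\ge1$ the weight $u^{z-1}/(1+u)^{z+1}$. The $r$th binomial moment is then $u^{r-1}$ for $r\ge1$, and the weight on $z\ge2$ is $u/(1+u)^2$. This resembles the families of inputs in~\cite{AS04} and Zhandry's small-range distributions~\cite{Zha12}. The difficulty for $k\ge3$ is to obtain a rate above $U$ without lengthening the tails.
\end{remark}

\section{Tight bounds for $k$-distinctness}

Our main theorem covers the gap problem and all error regimes at once.

\begin{theorem}\label{thm:main}
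There is a constant $c_k>0$ such that the following holds. Let $R\ge2n/(k-1)$, let $1\le m\le c_kn$, and let $e^{-n}\le\eps\le1/3$. Write $\ell=\ln(1/\eps)$. Then
\[
  \deg_\eps(\DIST^{k,m}_{n,R})\ge c_k\,n\left(\frac{\ell^2}{n(m+\ell)}\right)^{\gamma}.
\]
\end{theorem}

Taking $m=1$ and combining with Theorem~\ref{thm:upper}, we get the following.

\begin{corollary}\label{cor:dist}
For $R\ge2n/(k-1)$, $e^{-n}\le\eps\le1/3$, and all sufficiently large $n$,
\[
  \deg_\eps(\DIST^k_{n,R})=\Theta\bigl(n^{1-\gamma}\log^\gamma(1/\eps)\bigr).
\]
\end{corollary}

At the other end of the range of $m$ is a property testing problem. Call a list \emph{$\delta$-far from $k$-collision-free} if at least $\delta n$ entries must be changed to remove all $k$-collisions. A list with $k$-collisions at $\lceil\delta n\rceil$ values is $\delta$-far. So Theorem~\ref{thm:main}, with $\eps=1/3$, has the following consequence.

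\begin{corollary}\label{cor:test}
Let $R\ge2n/(k-1)$ and $1/n\le\delta\le c_k/2$. A bounded-error quantum algorithm that distinguishes $k$-collision-free lists from $\delta$-far ones makes $\Omega(n^{1-2\gamma}\delta^{-\gamma})$ queries.
\end{corollary}

Here $1-2\gamma=\frac12(1-\frac1{2^k-1})$. For constant $\delta$, this is the exponent of the tester in~\cite{AMSS24}. The lower bound in that paper is $\widetilde\Omega(n^{\frac12(1-\frac1k)})$.

\paragraph{Scope of the bounds.} We do not track the dependence of $c_k$ on $k$. We also do not claim that Theorem~\ref{thm:main} is tight for intermediate values of~$m$.

\subsection{Proof of the tight lower bound}

The first step is to pass from lists to frequencies. This reduction is standard~\cite{Amb05,BKT20}; we include it for completeness.

\begin{lemma}\label{lem:sym}
Let $R\ge2n/(k-1)$, $\eps\le1/3$, $N=\lfloor n/(2k)\rfloor$, and $D=\deg_\eps(\DIST^{k,m}_{n,R})$. There is a polynomial $p$ of the form~\eqref{eq:basis} such that, for all $z\in\N^N$ with $|z|\le N$:
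\begin{itemize}
\item $|p(z)|\le4/3$;
\item $p(z)\ge1-\eps$ if every $z_j$ is less than $k$;
\item $|p(z)|\le\eps$ if at least $m$ of the $z_j$ are at least $k$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $P$ be an approximant of degree $D$. Fix positions $N+1,\dots,n$ of the list, using only values above $2N$ and using each at most $k-1$ times. This is possible because $(R-2N)(k-1)\ge n$.

Given $y\in\{0,1,\dots,N\}^N$, fill position $i\le N$ with $y_i$ if $y_i\ne0$, and with $N+i$ otherwise. The $k$-collisions of the resulting list are exactly the $k$-collisions of $y$ at nonzero values.

As a function of $y$, the approximant $P$ is a linear combination of products of at most $D$ indicators $[y_i=j]$, with distinct positions $i$ and with $j\ne0$. Let $p(z)$ be its average over all $y$ in which each $j\in[N]$ occurs $z_j$ times. A product containing $r_j$ indicators of the value $j$, for each $j$, averages to
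\[
  \frac{(N-|r|)!}{N!}\prod_j r_j!\binom{z_j}{r_j}.
\]
So $p$ has the form~\eqref{eq:basis}, and the three properties are inherited from $P$.
\end{proof}

Independent frequencies may sum to more than $N$, and there Lemma~\ref{lem:sym} says nothing about $p$. The next lemma shows that this event contributes very little. Playing exponential tails against polynomial growth in this way follows~\cite{RS10,BKT20}.

\begin{lemma}\label{lem:overflow}
Let $p$ have the form~\eqref{eq:basis}, with $|p(z)|\le4/3$ for all $z\in\N^N$ with $|z|\le N$. Suppose $1\le D\le K\le N/160$. Let $(\pi_t)$ be given by Theorem~\ref{thm:path} with $U=N/(160K)$, and let $\bz\sim\pi_t^{\otimes N}$. Then $h(t)=\E p(\bz)$ is a polynomial of degree at most $D$, and for all $t\in[0,1]$,
\[
  \E\bigl[(1+|p(\bz)|)\,\mathbf 1_{|\bz|>N}\bigr]\le3e^{-3K}.
\]
\end{lemma}

\begin{proof}
The claim about $h$ follows from~\eqref{eq:basis}, independence, and property~(a).

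Fix $z\in\N^N$ with $W=|z|>N$. Take $W$ balls, of which $z_j$ have color $j$, and draw $w$ of them without replacement. Let $G(w)$ be the expected value of $p$ at the color counts of the sample. The expectation of the term indexed by $r$ in~\eqref{eq:basis} is its value at $z$ times $\binom{w}{|r|}/\binom{W}{|r|}$. Hence $G$ is a polynomial of degree at most $D$. Moreover $G(W)=p(z)$, and $|G(w)|\le4/3$ for $w=0,1,\dots,N$.

Interpolate $G$ at the nodes $0,d,2d,\dots,Dd$, where $d=\lfloor N/D\rfloor\ge N/(2D)$. This gives
\[
  |p(z)|\le\frac43\sum_{i=0}^D\frac{W^D}{d^D\,i!\,(D-i)!}
  \le\frac43\cdot\frac{(4DW/N)^D}{D!}\le\frac43\,e^{4DW/N}.
\]
Therefore, whenever $|z|>N$,
\[
  1+|p(z)|\le3e^{4K|z|/N}\le3e^{-4K}e^{8K|z|/N}.
\]
Finally $8K/N=1/(20U)$, so property~(b) gives $\E e^{8K|\bz|/N}\le(1+K/N)^N\le e^K$.
\end{proof}

We can now deduce the main theorem. Using Chebyshev growth to capture the dependence on $\eps$ goes back to~\cite{BCWZ99}.

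\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N$, $D$ and $p$ be as in Lemma~\ref{lem:sym}, and put $c_0=\min(\kappa/256,\,1/320)$. By taking $c_k$ small we may assume that $n$ is large and that $m\le c_0N$. The function is not constant, so $D\ge1$.

We may assume that $\ell\le c_0N$. Indeed, lowering $\ell$ to $c_0N$ cannot increase $D$, and it changes the claimed bound by at most a constant factor. We may also assume that $D\le N/320$, since the claimed bound is at most $c_kn$.

Apply Lemma~\ref{lem:overflow} with $K=D+\ell$. Its error term satisfies
\[
  3e^{-3K}\le3e^{-3}\eps^3\le\eps/50.
\]
At $t=0$ every $\bz_j$ is less than $k$, so
\[
  h(0)\ge1-\eps-\eps/50\ge0.66.
\]

Next put
\[
  t_1=\frac{32(m+\ell)}{\kappa NU^\beta}\le\frac14.
\]
For $t\in[t_1,1]$, the number of $j$ with $\bz_j\ge k$ is binomial. By property~(c), its mean is at least $32(m+\ell)$. By the Chernoff bound, it is less than $m$ with probability at most $e^{-4(m+\ell)}\le\eps/100$. Thus
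\[
  |h(t)|\le\eps+\frac43\cdot\frac{\eps}{100}+\frac{\eps}{50}\le1.1\,\eps
  \qquad\text{for all }t\in[t_1,1].
\]

Theorem~\ref{thm:cheb} now gives $e^{3D\sqrt{t_1}}\ge0.6/\eps\ge\eps^{-1/2}$. In other words,
\begin{equation}\label{eq:key}
  D\sqrt{t_1}\ge\ell/6.
\end{equation}
Since $t_1\le1/4$, this shows that $D\ge\ell/3$. Hence $K\le4D$ and $U\ge N/(640D)$. Substituting into~\eqref{eq:key} yields
\[
  D^{2+\beta}=\Omega\left(\frac{\ell^2N^{1+\beta}}{m+\ell}\right),
\]
and the theorem follows because $\gamma=1/(2+\beta)$.
\end{proof}

\begin{remark}
The exponent $\beta$ in Theorem~\ref{thm:path} cannot be increased. With a larger exponent, the argument above would contradict Theorem~\ref{thm:upper}.
\end{remark}

\section{Proof of the path theorem}\label{sec:proofs}

Fix $U\ge1$. No constant in this section depends on $U$.

We will draw $\bZ_t$ as a Poisson variable with a random mean $v$, so that its binomial moments become ordinary moments in $v$. We build the density of $v$ in $k-1$ stages. Each stage produces positive mass on a fine scale, together with an error of uncontrolled sign on a coarser scale. The mass produced by the preceding stage covers that error. Moments of order below $k$ need only be correct up to $O(1)$, because they can be repaired by adjusting the weights of $1,\dots,k-1$.

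\begin{definition}
A \emph{signed path of cost $B$} is a family $(g_t)_{0\le t\le1}$ of real measurable functions on $(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(P1)] $g_0=0$.
\item[(P2)] $\int_0^\infty v\,e^{v/(10U)}|g_t(v)|\,dv\le B$ for all $t$.
\item[(P3)] For each integer $r\ge1$,
\[
  \frac1{r!}\int_0^\infty v^rg_t(v)\,dv=\varphi_r(t)+e_r(t),
\]
where $\varphi_r$ is a polynomial of degree at most $r$, $|e_r(t)|\le B$ if $r<k$, and $e_r=0$ if $r\ge k$.
\end{enumerate}
A nonnegative function $H(t,v)$ is \emph{affordable} if there is a signed path of cost $O(1)$ with $g_t(v)\ge H(t,v)$ for all $t$ and $v$.
\end{definition}

Costs are subadditive and scale linearly. So a nonnegative combination of affordable functions is affordable, provided that its coefficients have sum $O(1)$ and the individual costs are uniformly bounded.

Put $L=k+2$. For an integer $j\ge1$ and a scale $s\in[1,U]$, define the \emph{envelope}
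\[
  H_{j,s}(t,v)=\min\Bigl(1,\frac{U^2t}{s^2}\Bigr)\,s^{-j-1}\Bigl(1+\frac vs\Bigr)^{-L}e^{-v/(5U)}.
\]
This describes mass on the scale $v\approx s$ whose $j$th moment reaches order $1$ at time $(s/U)^2$. Note that
\begin{equation}\label{eq:envcost}
  \int_0^\infty v\,e^{v/(10U)}H_{j,s}(t,v)\,dv\le s^{1-j}\le1.
\end{equation}
One stage of the construction is carried out by the next lemma.

\begin{lemma}\label{lem:stage}
Let $1\le j<k$ and $1\le s\le U$, and write $\tau=U^2t/s$. If $H_{j,s}$ is affordable, then so is
\[
  \min(1,\tau)\,b^{-j-2}e^{-v/b}
\]
for every $b\in[1,s]$, with cost bounded uniformly in $b$.
\end{lemma}

We derive Theorem~\ref{thm:path} from the lemma first, and then prove the lemma.

\begin{proof}[Proof of Theorem~\ref{thm:path}]
There are two steps: an induction on the scale, and a passage to integer-valued variables.

\paragraph{Induction on the scale.}
Let $s_j=U^{2^{1-j}}$. We claim that $H_{j,s_j}$ is affordable for $1\le j\le k-1$. The function $H_{1,U}$ is linear in $t$ and satisfies~\eqref{eq:envcost}, so it is itself a signed path of cost $1$.

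Suppose that the claim holds for some $j\le k-2$. Write $s=s_j$, $\sigma=s_{j+1}=\sqrt s$, and $\tau=U^2t/s$. Then
\[
  H_{j+1,\sigma}(t,v)=\min(1,\tau)\,\sigma^{-j-2}(1+v/\sigma)^{-L}e^{-v/(5U)}.
\]

If $v\le s$, let $b=2^i\sigma$, where $i\ge0$ is as large as possible subject to $b\le\max(v,\sigma)$. Then $b\le s$, $v\le2b$, and $1+v/\sigma\ge b/\sigma$. Since $L\ge j+3$,
\[
  H_{j+1,\sigma}(t,v)\le\min(1,\tau)\,\frac\sigma b\,b^{-j-2}
  \le e^2\,2^{-i}\min(1,\tau)\,b^{-j-2}e^{-v/b}.
\]
If $v>s$, we use $\sigma\le s$ and $\min(1,\tau)/s\le\min(1,\tau/s)$ to get
\[
  H_{j+1,\sigma}(t,v)\le\min(1,\tau)\,s^{L-j-2}v^{-L}e^{-v/(5U)}\le2^LH_{j,s}(t,v).
\]
Consequently, for all $v$,
\[
  H_{j+1,\sigma}(t,v)\le2^LH_{j,s}(t,v)
  +e^2\sum_{i\ge0:\ 2^i\sigma\le s}2^{-i}\min(1,\tau)\,(2^i\sigma)^{-j-2}e^{-v/(2^i\sigma)}.
\]
The right side is affordable by Lemma~\ref{lem:stage}. This proves the claim.

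Now apply Lemma~\ref{lem:stage} once more, with $j=k-1$, $s=s_{k-1}$ and $b=1$. Since $U^2/s_{k-1}=U^\beta$, we obtain a signed path of cost $B=O(1)$ with
\begin{equation}\label{eq:final}
  g_t(v)\ge\min(1,U^\beta t)\,e^{-v}\ge0.
\end{equation}

\paragraph{Passing to the integers.}
For integers $z\ge1$, let
\[
  \lambda_t(z)=\int_0^\infty e^{-v}\frac{v^z}{z!}\,g_t(v)\,dv\ge0.
\]
The formula for the binomial moments of a Poisson variable gives
\[
  \sum_{z\ge1}\binom zr\lambda_t(z)=\varphi_r(t)+e_r(t)\qquad(r\ge1).
\]
Define $\lambda'_t(z)=\lambda_t(z)$ for $z\ge k$, and
\[
  \lambda'_t(z)=\lambda_t(z)+2^kB-\sum_{r=z}^{k-1}(-1)^{r-z}\binom rz e_r(t)
  \qquad(1\le z<k).
\]
The last sum is at most $2^kB$ in absolute value, so $\lambda'_t\ge0$. By binomial inversion, $\sum_z\binom zr\lambda'_t(z)$ equals $\varphi_r(t)$ plus a constant, for every $r\ge1$.

Let $\theta=1/(20U)$. Using $e^\theta-1\le2\theta$ and (P2), we have
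\[
  \sum_{z\ge1}(e^{\theta z}-1)\lambda_t(z)
  =\int_0^\infty\bigl(e^{v(e^\theta-1)}-1\bigr)g_t(v)\,dv
  \le2\theta\int_0^\infty v\,e^{2\theta v}g_t(v)\,dv\le2\theta B.
\]
The adjustments at $z<k$ add $O(\theta)$ to this sum. Hence there is a constant $C_1$ with
\[
  \sum_{z\ge1}(e^{\theta z}-1)\lambda'_t(z)\le C_1\theta.
\]
In particular $\sum_z\lambda'_t(z)\le C_1$.

Set $\pi_t(z)=\lambda'_t(z)/(8C_1)$ for $z\ge1$, and put the remaining probability on $z=0$. Properties (a) and (b) follow from what we have just shown. For (c), note that (P1) gives $\pi_0(z)=0$ for $z\ge k$, while~\eqref{eq:final} gives $\lambda_t(k)\ge2^{-k-1}\min(1,U^\beta t)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:stage}}

We define the signed path as a sum of residues of a rational function. A pole at a positive number $a$ contributes mass on the scale $v\approx a$. One pole stays fixed at $b$ and supplies the mass that we want. A second pole moves to the right as $t$ grows. It is deflected off the real axis, if necessary, when it reaches the scale $s$, and this keeps the tails light.

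\begin{proof}[Proof of Lemma~\ref{lem:stage}]
Suppose first that $b>s/32$. We have
\[
  \frac{\min(1,\tau)}{s}\le\min\Bigl(1,\frac\tau s\Bigr)
  \qquad\text{and}\qquad
  e^{-v/b}\le e^{-v/s}\le C(1+v/s)^{-L}e^{-v/(5U)}.
\]
So the function in the lemma is at most $C\,H_{j,s}$, and we are done. From now on we assume that $1\le b\le s/32$.

\paragraph{The construction.}
For a complex variable $\xi$, let
\[
  q_t(\xi)=(\xi-s)(\xi-3b)+tU(U-\xi),
\]
\[
  \Phi_t(\xi)=-\frac{tU^2}{q_t(\xi)}\cdot\frac{\xi-2b}{\xi-b}\cdot
  \Bigl(\frac{s}{s-\xi}\Bigr)^{2L+2}\cdot\xi^{-j-2}.
\]
Define
\[
  g_t(v)=\sum_{a\ne0}\Res_{\xi=a}\ \Phi_t(\xi)\,e^{-v/\xi},
\]
where the sum runs over the nonzero poles of $\Phi_t$. This function is real, because $\Phi_t$ has real coefficients. Also $g_0=0$, which is (P1). In the estimates below we fix $t\in(0,1]$.

\paragraph{Locating the poles.}
Let $a_1,a_2$ be the roots of $q_t$. Then $a_1+a_2=s+3b+tU$ and $a_1a_2=3bs+tU^2$. Hence
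\begin{equation}\label{eq:roots}
  s\le a_1+a_2\le3U,\qquad tU^2\le a_1a_2\le U(a_1+a_2).
\end{equation}
If the roots are real, order them so that $a_1\le a_2$. Since $q_t>0$ on $(-\infty,3b)$, we have
\[
  3b\le a_1\le a_2,\qquad s/2\le a_2\le3U.
\]
If the roots are not real, then by~\eqref{eq:roots} each root $a$ satisfies
\[
  \operatorname{Re}a\ge s/2,\qquad|a|^2\le2U\operatorname{Re}a.
\]

Choose $\rho\in\{s/16,\,s/8\}$. If the roots are real, choose it so that $|a_1-\rho|\ge s/32$. Let $\Gamma$ be the circle with diameter $[\rho,4U]$. Its equation is
\begin{equation}\label{eq:circle}
  (\rho+4U)\operatorname{Re}\xi=|\xi|^2+4U\rho.
\end{equation}

We claim that each of $b,s,a_1,a_2$ is at distance at least $s/32$ from $\Gamma$. A real point is nearest to one of the two ends of the diameter, so the claim is immediate for the real points. In fact $s$ is at distance at least $7s/8$. For a nonreal root $a$, let $\xi_0$ and $r_0\le2U$ be the center and radius of $\Gamma$. Then
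\[
  r_0^2-|a-\xi_0|^2=(\rho+4U)\operatorname{Re}a-|a|^2-4U\rho
  \ge2U\operatorname{Re}a-4U\rho\ge Us/2.
\]
So $a$ lies inside $\Gamma$, at distance at least $(Us/2)/(2r_0)\ge s/8$ from it. This proves the claim.

It follows that the only nonzero poles outside $\Gamma$ are $b$ and, when it is real and less than $\rho$, the root $a_1$. Both poles are simple. Thus
\begin{equation}\label{eq:split}
  g_t(v)=w\,e^{-v/b}+w'\,e^{-v/a_1}+J_t(v),
  \qquad
  J_t(v)=\frac1{2\pi i}\oint_\Gamma\Phi_t(\xi)\,e^{-v/\xi}\,d\xi.
\end{equation}
Here $w$ and $w'$ are the residues of $\Phi_t$ at $b$ and $a_1$. The middle term is omitted if $a_1$ lies inside $\Gamma$.

\paragraph{The poles outside $\Gamma$.}
The residue at $b$ is
\[
  w=\frac{tU^2}{q_t(b)}\Bigl(\frac s{s-b}\Bigr)^{2L+2}b^{-j-1}.
\]
The value $q_t(b)=2b(s-b)+tU(U-b)$ lies between $tU^2/2$ and $2bs+tU^2$. Therefore
\begin{equation}\label{eq:w}
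  \tfrac13\min(1,\tau)\,b^{-j-2}\le\frac{\tau}{2b+\tau}\,b^{-j-1}\le w\le C\,b^{-j-1}.
\end{equation}

If $a_1$ lies outside $\Gamma$, then $3b\le a_1\le s/8\le a_2/4$, and
\[
  w'=\frac{tU^2}{a_2-a_1}\cdot\frac{a_1-2b}{a_1-b}\cdot
  \Bigl(\frac s{s-a_1}\Bigr)^{2L+2}a_1^{-j-2}.
\]
Every factor is positive. Using $tU^2\le a_1a_2$, we get
\begin{equation}\label{eq:wprime}
  0\le w'\le C\,a_1^{-j-1}.
\end{equation}

\paragraph{The poles inside $\Gamma$.}
We will show that
\begin{equation}\label{eq:junk}
  |J_t(v)|\le C\,H_{j,s}(t,v).
\end{equation}
Let $\xi\in\Gamma$, and write $\zeta=s^2/|\xi|^2$. Since $|\xi|\ge s/16$, we have $\zeta\le256$. The distance bounds above give
\[
  \Bigl|\frac{\xi-2b}{\xi-b}\Bigr|\le2,\qquad
  \Bigl|\frac s{s-\xi}\Bigr|\le\frac{3s}{|\xi|}=3\sqrt\zeta.
\]
They also give two bounds on the first factor of $\Phi_t$:
\[
  \frac{tU^2}{|q_t(\xi)|}\le32^2\,\frac{tU^2}{s^2},
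  \qquad
  \frac{tU^2}{|q_t(\xi)|}\le\prod_{i=1}^2\frac{|a_i|}{|\xi-a_i|}
  \le\Bigl(1+\frac{32|\xi|}{s}\Bigr)^2.
\]
So that factor is at most $C\min(1,tU^2/s^2)/\zeta$. Altogether,
\[
  |\Phi_t(\xi)|\le C\min\Bigl(1,\frac{tU^2}{s^2}\Bigr)\,s^{-j}\,\frac{\zeta^L}{|\xi|^2}.
\]

Next, \eqref{eq:circle} and $\rho+4U\le5U$ imply that
\[
  \operatorname{Re}\frac1\xi\ge\frac1{5U}+\frac{4\rho}{5|\xi|^2}\ge\frac1{5U}+\frac{\zeta}{20s}.
\]
Moreover,
\[
  \zeta^L(1+v/s)^Le^{-\zeta v/(20s)}\le\sup_{u\ge0}\,(256+u)^Le^{-u/20}\le C.
\]
Combining the last three displays, we find that
\[
  \bigl|\Phi_t(\xi)\,e^{-v/\xi}\bigr|\le C\,H_{j,s}(t,v)\,\frac{s}{|\xi|^2}.
\]
Finally, $\oint_\Gamma|d\xi|/|\xi|^2$ is the length of the image of $\Gamma$ under $\xi\mapsto1/\xi$. That image is a circle of diameter at most $1/\rho\le16/s$. This proves~\eqref{eq:junk}.

We can now check (P2). A term $a^{-j-1}e^{-v/a}$ with $1\le a\le U$ contributes $O(a^{1-j})=O(1)$ to the integral there. So (P2) holds with $B=O(1)$, by~\eqref{eq:split}--\eqref{eq:junk} and~\eqref{eq:envcost}.

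\paragraph{The moments.}
When $\operatorname{Re}\xi>0$ we have $\frac1{r!}\int_0^\infty v^re^{-v/\xi}\,dv=\xi^{r+1}$. Integrating~\eqref{eq:split} and applying the residue theorem gives
\[
  \frac1{r!}\int_0^\infty v^rg_t(v)\,dv=\sum_{a\ne0}\Res_{\xi=a}\ \Phi_t(\xi)\,\xi^{r+1}
  =\varphi_r(t)+e_r(t),
\]
where
\[
  \varphi_r(t)=\frac1{2\pi i}\oint_{|\xi|=10U}\Phi_t(\xi)\,\xi^{r+1}\,d\xi,
  \qquad
  e_r(t)=-\Res_{\xi=0}\ \Phi_t(\xi)\,\xi^{r+1}.
\]

If $r>j$, then $\Phi_t(\xi)\xi^{r+1}$ has no pole at $0$, so $e_r=0$. This covers every $r\ge k$. For $r\le j$, compute the residue on the circle $|\xi|=1/2$. The points $b,s,a_1,a_2$ all have modulus at least $1$. Hence, on this circle,
\[
  \frac{tU^2}{|q_t(\xi)|}\le\prod_{i=1}^2\frac{|a_i|}{|a_i|-1/2}\le4,
\]
and the other factors of $\Phi_t$ are $O(1)$. So $|e_r(t)|\le C$.

It remains to bound the degree of $\varphi_r$. For $|\xi|\ge10U$ and $t\in[0,1]$, we have the uniformly convergent expansion
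\[
  \frac t{q_t(\xi)}=\sum_{i\ge1}t^i\,\frac{\bigl(U(\xi-U)\bigr)^{i-1}}{\bigl((\xi-s)(\xi-3b)\bigr)^i}.
\]
As $\xi\to\infty$, the coefficient of $t^i$ here decays like $|\xi|^{-i-1}$. So the coefficient of $t^i$ in $\Phi_t(\xi)\xi^{r+1}$ is holomorphic for $|\xi|\ge10U$ and decays at least like $|\xi|^{r-i-2}$. For $i>r$ its contour integral vanishes, as we see by enlarging the circle. Thus $\varphi_r$ is a polynomial of degree at most $r$, and (P3) holds.

\paragraph{Conclusion.}
We have shown that $g$ is a signed path of cost $O(1)$. By~\eqref{eq:split}--\eqref{eq:junk}, there is a constant $C_2$ such that
\[
  g_t(v)\ge\tfrac13\min(1,\tau)\,b^{-j-2}e^{-v/b}-C_2H_{j,s}(t,v).
\]
By hypothesis, some signed path $g^*$ of cost $O(1)$ satisfies $g^*_t(v)\ge H_{j,s}(t,v)$. Then $3(g+C_2g^*)$ is a signed path of cost $O(1)$, and it dominates $\min(1,\tau)\,b^{-j-2}e^{-v/b}$.
\end{proof}

\end{document}
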